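\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\slim}{\operatorname*{s-lim}}

\title{Self-consistent point coupling: relaxation to steady states\\
at zero temperature and soliton resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

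\begin{abstract}
A thin quantum well between two leads is modelled by a point interaction. Its strength is a polynomial in the carrier density at the well, plus a switching term. The leads are at zero temperature and have arbitrary chemical potentials. We prove that every solution with bounded density approaches the set of self-consistent steady states, and that its current is asymptotically given by the Landauer-B\"uttiker formula. Nothing is assumed to be small, and bound states are allowed. For empty leads we obtain global attraction to solitary waves for the Schr\"odinger equation coupled to a nonlinear oscillator, a problem left open by the work of Komech and Komech on the Klein-Gordon equation. In that case we also prove soliton resolution for large data.
\end{abstract}

\section{Introduction}

This paper is about the long time behavior of self-consistent transport through a quantum well. Carriers which accumulate in the well change the potential they feel, so the Hamiltonian depends on time through the state itself. Device models take it for granted that the system settles down, and then solve a stationary Schr\"odinger-Poisson problem \cite{BKNR}. We ask whether it does settle down.

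In order to find the distribution function which should enter that stationary problem, Cornean, Neidhardt and Zagrebnov \cite{CNZ} studied a well coupled to two leads by point interactions of prescribed time dependent strength. They showed that the absolutely continuous part of the limiting state is independent of the switching, whereas the bound states remember it. Adiabatic switching of a bias was treated in \cite{CDP,CJN}. Convergence for interacting and for self-consistent dynamics was obtained in \cite{CMP,CM}, under the assumptions of weak interaction and absence of bound states.

We let the state determine the strength of the point interaction. Concentrated nonlinearities of this kind are a standard model for charge accumulation in heterostructures \cite{JPS,Ni,AT}. In $\gH:=L^2(\R)$ put
\[
p:=-i\frac{d}{dx},\qquad H_0:=p^2,\qquad H_g:=H_0+g\,\delta(x),\quad g\in\R .
\]
We study the nonlinear quantum Liouville equation
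\begin{equation}\label{liou}
i\frac{\partial}{\partial t}\gr(t)=[H_{g(t)},\gr(t)],\qquad
g(t)=a(n(t))+\kappa(t),\qquad n(t)=\gr(t;0,0),
\end{equation}
for $t\ge0$. Here $\gr(t;x,x')$ is the integral kernel of $\gr(t)$, so $n(t)$ is the carrier density at the well. The function $\kappa$ describes how a gate is switched. The Hartree law is $a(n)=g_0+Un$ with $U>0$.

Initially the wire carries a steady current, together with a finite number of additional carriers:
\begin{equation}\label{init}
\gr(0)=\gr_0:=F(p)+Q,\qquad
F(p):=\begin{cases}f_L(p^2),&p>0,\\ f_R(p^2),&p<0.\end{cases}
\end{equation}

\begin{ass}\label{ass}
(i) The functions $f_L,f_R\ge0$ are bounded, non-increasing, and vanish on $(\mu,\infty)$ for some $\mu\ge0$. If $F=0$ we take $\mu=0$.

(ii) $Q\ge0$ and $\Tr(1+H_0)Q<\infty$.

(iii) $a$ is a real, non-constant polynomial. We put $A(n):=\int_0^na(s)ds$.

(iv) $\kappa$ is real and absolutely continuous, $\dot\kappa\in L^1(0,\infty)$, and $\kappa(t)\to0$ as $t\to\infty$.
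\end{ass}

Condition (i) covers two Fermi seas with different chemical potentials. It also covers the zero temperature limits $c(\mu_{L,R}-E)_+$ of the distributions used in \cite{CNZ}.

The wave operator $W_g:=\slim_{t\to-\infty}e^{itH_g}e^{-itH_0}$ exists and is complete. For $g<0$ the only eigenfunction of $H_g$ is $e^{-|g||x|/2}$, with eigenvalue $-g^2/4$. For $g\ge0$ there is none \cite{AGHH}. Let $P_g$ be the eigenprojection, with $P_g=0$ for $g\ge0$. For $\nu\ge0$ the state
\[
\gr_{g,\nu}:=W_gF(p)W_g^*+\nu P_g
\]
commutes with $H_g$. Its density at the origin is $N(g)+\frac12\nu g_-$, where
\[
N(g):=\frac1{2\pi}\int_\R F(p)\frac{4p^2}{4p^2+g^2}\,dp,\qquad g_-:=\max(-g,0).
\]

\begin{defn}
We call $\gr_{g,\nu}$ a \emph{self-consistent steady state} if
\begin{equation}\label{sc}
g=a\bigl(N(g)+\tfrac12\nu g_-\bigr).
\end{equation}
\end{defn}

\subsection{The strategy}

The value $h(t)$ of the wave functions at the origin is a Hilbert space valued signal with $\|h(t)\|^2=n(t)$. The energy available for exciting carriers above $\mu$ is finite. Hence every limit of time translates of $h$ contains only frequencies $\omega\le\mu$. We must show that the coupling $g$ of such a limit is constant.

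This scheme is due to Komech and Komech \cite{KK}, who used it for the Klein-Gordon field coupled to a nonlinear oscillator. There the surviving frequencies lie in a bounded interval, and Titchmarsh's convolution theorem leaves only one of them. For the Schr\"odinger equation they fill a half-line, and that argument breaks down. Moreover, the linear equation alone does not force $g$ to be constant: there are non-constant periodic couplings which keep a particle trapped forever \cite{CCLR}.

Our new step is to continue the limit to complex time. The one-sided spectrum makes $g$ meromorphic in the whole plane. Near a pole of $g$, the linear equation forces each component of $h$ either to stay bounded or to grow faster than any power. The relation $g=a(n)$, on the other hand, forces $n$ to grow like a power. So there are no poles. Then $g$ has compact spectrum by a theorem of Krein, and Titchmarsh's theorem becomes available again.

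\subsection{Outline of results}

The main result is Theorem \ref{main}. It applies to every global solution with bounded density. All solutions are of this kind if the leading coefficient of $a$ is positive.

The theorem says that every limit point of $\gr(t)$ as $t\to\infty$, in the local trace norm, is a self-consistent steady state. No oscillation survives, and no ergodic mean is needed. If $a$ is non-negative and non-decreasing on $[0,\infty)$, then $\gr(t)$ has a limit, and this limit depends neither on the switching $\kappa$ nor on $Q$. This is a nonlinear counterpart of the main result of \cite{CNZ}.

For empty leads and a pure state, \eqref{liou} becomes
\begin{equation}\label{nls}
i\partial_t\psi=-\partial_x^2\psi+\bigl(a(|\psi(t,0)|^2)+\kappa(t)\bigr)\psi(t,0)\,\delta(x),\qquad \psi(0)\in H^1(\R).
\end{equation}
Global attraction to solitary waves for this equation, with $\kappa=0$, is listed as an open problem in the survey \cite{KKo}. To our knowledge it has remained open, although asymptotic stability near suitable solitary waves is known \cite{BKKS}. Theorem \ref{main} settles it, for the class of nonlinearities considered in \cite{KK}.

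Theorem \ref{soliton} goes further. It shows that a solution of \eqref{nls} is the sum of at most one solitary wave, a free wave, and a remainder tending to zero in $\dot H^1\cap L^\infty$. For more general nonlinear Schr\"odinger equations, a free wave can be split off from large solutions \cite{Tao,SW}, but those results do not identify the part which stays behind.

The restrictions should be kept in mind. The nonlinearity is polynomial and sits at one point, and the reservoir distributions have compact support. If the leads are filled and a bound state is present, we prove attraction to the set of steady states but do not exclude an ever slower drift along this set.

\medskip
Section \ref{s2} collects what we need about the linear equation. Section \ref{s3} deals with the nonlinear Liouville equation and contains Theorems \ref{main} and \ref{soliton}. The current is computed in Section \ref{s4}.

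\section{Technical preliminaries}\label{s2}

Scalar products are antilinear in the first argument. The trace norm and the Hilbert-Schmidt norm are $\|\cdot\|_1$ and $\|\cdot\|_{\rm HS}$.

\subsection{Spectra of bounded functions}

For a bounded function $u$ on $\R$ with values in a Hilbert space we put $\hat u(\omega)=\int e^{i\omega t}u(t)dt$, in the sense of distributions, and
\[
\spec u:=\operatorname{supp}\hat u,\qquad \tp u:=\sup\spec u .
\]
Thus $e^{-i\omega t}$ has spectrum $\{\omega\}$. We write $D=i\partial_t$, and $\chi(D)$ for multiplication of $\hat u$ by $\chi$. For $\chi\in C_c^\infty$ this is convolution with a Schwartz function. We use three classical facts \cite{Ko,Le}.

\begin{itemize}
\item[(F1)] One has $\tp u\le\mu$ if and only if $e^{i\mu t}u(t)$ is the boundary value of a bounded holomorphic function on the upper half-plane. A bounded function with spectrum $\{0\}$ is constant.
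\item[(F2)] (Titchmarsh) If $u,v$ are non-zero bounded scalar functions with spectra bounded above, then $\tp(uv)=\tp u+\tp v$.
\item[(F3)] (Krein) An entire function which is a quotient of bounded holomorphic functions in each of the half-planes $\pm\im z>0$ is of exponential type. If it is also bounded on $\R$, its spectrum is compact.
\end{itemize}

\subsection{Time dependent point interactions}

The material of this subsection is standard; compare \cite{Ya,AT}. Let $\Pi_\Lambda$ be the spectral projection of $p$ on $[-\Lambda,\Lambda]$ and $\delta_\Lambda:=\Pi_\Lambda\delta\in\gH$. Put
\[
K(t):=(4\pi it)^{-1/2},\qquad K_\Lambda(t):=\frac1{2\pi}\int_{-\Lambda}^\Lambda e^{-itp^2}dp .
\]
Then $|K_\Lambda(t)|\le C|t|^{-1/2}$ and $K_\Lambda\to K$ in $L^1_{\rm loc}$.

\begin{lem}\label{green}
Let $\varphi\in\gH$ and $w\in L^2_{\rm loc}$. The function
\begin{equation}\label{duh}
\psi(t)=e^{-i(t-s)H_0}\varphi-i\int_s^te^{-i(t-\tau)H_0}\delta\,w(\tau)\,d\tau
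\end{equation}
is continuous in $\gH$, and $\langle\delta_\Lambda,\psi(\cdot)\rangle$ converges in $L^2_{\rm loc}$ to
\begin{equation}\label{trace}
y(t)=(e^{-i(t-s)H_0}\varphi)(0)-i\int_s^tK(t-\tau)w(\tau)\,d\tau .
\end{equation}
We call $w$ the source and $y$ the trace of $\psi$. For two such functions,
\begin{equation}\label{gr}
\frac{d}{dt}\langle\psi_1,\psi_2\rangle=i\,\overline{w_1}\,y_2-i\,\overline{y_1}\,w_2 .
\end{equation}
\end{lem}

\begin{proof}
For a bounded interval $I$, Schur's test gives
\[
\Bigl\|\int_Ie^{i\tau H_0}\delta_\Lambda w(\tau)d\tau\Bigr\|^2\le C|I|^{1/2}\|w\|^2_{L^2(I)}
\]
uniformly in $\Lambda$. This defines \eqref{duh} and shows its continuity. By duality, $\varphi\mapsto(e^{-i\,\cdot\,H_0}\varphi)(0)$ is bounded from $\gH$ to $L^2(I)$. The convergence of $K_\Lambda$ now gives \eqref{trace}. Identity \eqref{gr} is immediate for $\Pi_\Lambda\psi_1$ and $\Pi_\Lambda\psi_2$, and we let $\Lambda\to\infty$.
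\end{proof}

Let $g$ be a bounded real function. With $w=gy$, equation \eqref{trace} is a Volterra equation, which is solved uniquely by iteration. We write $\psi(t)=U_g(t,s)\varphi$. By uniqueness and \eqref{gr}, $U_g$ is a unitary propagator. For constant $g$ it equals $e^{-i(t-s)H_g}$. The iteration gives
\begin{equation}\label{smooth}
\sup_t\|y\|_{L^2(t,t+1)}\le C\|\varphi\|,
\end{equation}
where $C$ depends only on $\sup|g|$. It also shows that $U_g(t,s)$ is strongly continuous under locally uniform convergence of $g$.

Away from $\omega=0$, the Fourier transform of $iK1_{t>0}$ is the smooth, non-vanishing function
\[
G(\omega):=\frac1{2\sqrt{-\omega}}\quad(\omega<0),\qquad G(\omega):=\frac{i}{2\sqrt\omega}\quad(\omega>0).
\]
Suppose that $w$ vanishes for $t<s$ and is uniformly locally square integrable. Let $u(t)=-i\int_s^tK(t-\tau)w(\tau)d\tau$ for $t>s$, and $u(t)=0$ for $t\le s$. Fubini's theorem gives
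\begin{equation}\label{freq}
\chi(D)u=-(\chi G)(D)w,\qquad\chi\in C_c^\infty(\R\setminus\{0\}).
\end{equation}

\subsection{The incoming wave operator}

\begin{lem}\label{cook}
For bounded real $g$, the limit $\Omega_g:=\slim_{T\to\infty}U_g(0,-T)e^{iTH_0}$ exists. If $g_j$ are uniformly bounded, $g_j\to g$ locally uniformly and $T_j\to\infty$, then $U_{g_j}(0,-T_j)e^{iT_jH_0}\to\Omega_g$ strongly.
\end{lem}

\begin{proof}
Let the Fourier transform of $\varphi$ belong to $C_c^\infty(\R\setminus\{0\})$. Then $e_\varphi(t):=(e^{-itH_0}\varphi)(0)$ is a Schwartz function. Apply \eqref{gr} to $U_g(t,0)\varphi'$ and $e^{-itH_0}\varphi$, with an arbitrary $\varphi'\in\gH$, and use \eqref{smooth}. For $T'>T\ge1$ this gives
\[
\|U_g(0,-T)e^{iTH_0}\varphi-U_g(0,-T')e^{iT'H_0}\varphi\|\le C/T ,
\]
where $C$ depends only on $\varphi$ and $\sup|g|$. Both claims follow by density.
\end{proof}

\section{The quantum Liouville equation}\label{s3}

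\subsection{Solutions and the energy inequality}

Let $\gk$ be the dual space of $\gH$. Since $\gr_0\le C(1+H_0)^{-1}$, the operator $\gr_0^{1/2}$ maps $\gH$ boundedly into $H^1(\R)$. Hence
\[
e(t)\xi:=(e^{-itH_0}\gr_0^{1/2}\xi)(0),\qquad\xi\in\gH,
\]
defines a bounded continuous function $e:\R\to\gk$. Consider the equation
\begin{equation}\label{volt}
h(t)=e(t)-i\int_0^tK(t-s)q(s)\,ds,\qquad q=gh,\qquad g=a(\|h\|^2)+\kappa .
\end{equation}
By the contraction principle it has a unique maximal continuous solution, which is global unless $\|h\|$ becomes unbounded in finite time. Put
\[
\gr(t):=U_g(t,0)\gr_0U_g(t,0)^*.
\]
The component $h(t)\xi$ is the trace of $U_g(t,0)\gr_0^{1/2}\xi$. Therefore $n(t):=\|h(t)\|^2=\gr(t;0,0)$. This is what we mean by the solution of \eqref{liou}, \eqref{init}.

The next proposition uses the energy relative to a Fermi sea, in the spirit of \cite{LS}.

\begin{prop}\label{energy}
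As long as the solution exists,
\begin{equation}\label{en}
\Tr(H_0-\mu)_+\gr(t)+A(n(t))+\kappa(t)n(t)\le\Tr H_0Q+A(n(0))+\kappa(0)n(0)+\int_0^t\dot\kappa\,n\,ds .
\end{equation}
If the leading coefficient of $a$ is positive, the solution is global and $n$ is bounded.
\end{prop}

\begin{proof}
Averaging a state over the reflection $x\mapsto-x$ commutes with the dynamics and changes no term in \eqref{en}. So we may assume that $F(p)=f(H_0)$, with $f=(f_L+f_R)/2$.

Fix $\Lambda^2>\mu$ and replace the point interaction by $g|\delta_\Lambda\rangle\langle\delta_\Lambda|$. In \eqref{volt} this replaces $K$ by $K_\Lambda$, and $e$ by a function which converges to $e$ uniformly as $\Lambda\to\infty$. On compact subintervals of the existence interval, the new $h$ and $g$ therefore converge uniformly to the old ones, and the new propagators converge strongly. By lower semicontinuity of the trace, it suffices to prove \eqref{en} for the regularized problem restricted to the invariant subspace $\operatorname{Ran}\Pi_\Lambda$.

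On this subspace $H_0$ is bounded. If $U=U(t,0)$ is the propagator, then $Ue^{itH_0}-1$ is trace class by Duhamel's formula. Hence
\[
\mathcal E(t):=\Tr H_0\bigl(\gr(t)-f(H_0)\bigr)
\]
is well defined. Cyclicity of the trace gives
\[
\dot{\mathcal E}=-ig\,\langle\delta_\Lambda,[\gr,H_0]\delta_\Lambda\rangle=-g\,\dot n .
\]
Thus \eqref{en} holds with equality if its first term is replaced by $\mathcal E(t)$.

Write $f(H_0)=\int E_\lambda\,dm(\lambda)$, where $E_\lambda=1_{[0,\lambda]}(H_0)$ and $m$ is a finite positive measure on $[0,\mu]$. For $E'_\lambda:=UE_\lambda U^*$, the difference $E'_\lambda-E_\lambda$ is trace class and has trace zero. Therefore
\begin{align*}
\Tr H_0(E'_\lambda-E_\lambda)&=\Tr(H_0-\lambda)_+E'_\lambda+\Tr(\lambda-H_0)_+(1-E'_\lambda)\\
&\ge\Tr(H_0-\mu)_+E'_\lambda .
\end{align*}
Integrating in $\lambda$ and adding the contribution of $Q$, we get $\mathcal E(t)\ge\Tr(H_0-\mu)_+\gr(t)$. This proves \eqref{en}.

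If the leading coefficient is positive, then $A(n)\ge cn^2-C$ for $n\ge0$. By \eqref{en}, the quantity $n_*=\sup_{s\le t}n(s)$ obeys $cn_*^2\le C(1+n_*)$ uniformly in $t$.
\end{proof}

\emph{From now on the solution is assumed to be global, with $n$ bounded.} We extend $h$ and $q$ by zero to $t<0$, and $g$ by its value at $0$.

\begin{lem}\label{bounds}
For all $t\ge0$ and $0\le s\le1$,
\begin{gather}
\Tr(H_0-\mu)_+\gr(t)\le C,\qquad\gr(t)\le C(1+H_0)^{-1},\label{b1}\\
\|h(t+s)-h(t)\|\le Cs^{1/4},\label{b2}\\
\int_\R(p^2-\mu)_+\Bigl\|\int_0^te^{ip^2\tau}q(\tau)d\tau\Bigr\|^2dp\le C .\label{b3}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from \eqref{en}. The second follows from it, since
\[
\gr(t)^{1/2}(1+H_0)\gr(t)^{1/2}\le(1+\mu)\|\gr_0\|+\Tr(H_0-\mu)_+\gr(t).
\]
For \eqref{b2}, start \eqref{trace} at time $t$. The integral term is $O(s^{1/2})$. The free term differs from $h(t)$ by at most $C\|(e^{isH_0}-1)\delta\|_{H^{-1}}\le Cs^{1/4}$. Finally, by \eqref{duh},
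\[
e^{itH_0}U_g(t,0)\gr_0^{1/2}-\gr_0^{1/2}=-i\int_0^te^{i\tau H_0}\delta\,q(\tau)\,d\tau .
\]
Multiply on the left by $(H_0-\mu)_+^{1/2}$ and take Hilbert-Schmidt norms. This gives \eqref{b3}.
\end{proof}

\subsection{Limit trajectories}

Let $t_j\to\infty$. By Lemma \ref{bounds} we can pass to a subsequence along which
\[
g(t_j+\cdot)\to g_\infty\ \text{ locally uniformly},\qquad\gr(t_j)\to\gr_\infty\ \text{ weakly}.
\]
Put $U_\infty(t):=U_{g_\infty}(t,0)$ and $\Omega:=\Omega_{g_\infty}$. Then $\gr(t_j+t)$ converges weakly to $U_\infty(t)\gr_\infty U_\infty(t)^*$, which also obeys \eqref{b1}. We may therefore define bounded functions $h_\infty,q_\infty:\R\to\gk$ by
\[
h_\infty(t)\xi:=(U_\infty(t)\gr_\infty^{1/2}\xi)(0),\qquad q_\infty:=g_\infty h_\infty .
\]

\begin{prop}\label{limit}
The function $h_\infty$ is continuous, and $g_\infty=a(\|h_\infty\|^2)$. Moreover,
\begin{gather}
\tp h_\infty\le\mu,\qquad\tp q_\infty\le\mu,\label{l1}\\
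\chi(D)h_\infty=-(\chi G)(D)q_\infty\quad\text{for }\chi\in C_c^\infty(\R\setminus[0,\mu]),\label{l2}\\
\gr_\infty\Omega=\Omega F(p).\label{l3}
\end{gather}
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{corr}
\langle h(t_j+s),h(t_j+t)\rangle\to\langle h_\infty(s),h_\infty(t)\rangle .
\end{equation}
By \eqref{b1}, replacing $\delta$ by $\delta_\Lambda$ changes both sides by $O(\Lambda^{-1/2})$, uniformly in $j$. After this replacement the left side is
\[
\bigl\langle U_g(t_j,t_j+t)\delta_\Lambda,\ \gr(t_j)\,U_g(t_j,t_j+s)\delta_\Lambda\bigr\rangle .
\]
It converges because the propagators converge strongly. This proves \eqref{corr}. The continuity of $h_\infty$ and the formula for $g_\infty$ follow.

By \eqref{corr} and dominated convergence, for $\chi_1,\chi_2\in C_c^\infty$,
\[
\|(\chi_1(D)h+\chi_2(D)q)(t_j+t)\|\to\|(\chi_1(D)h_\infty+\chi_2(D)q_\infty)(t)\| .
\]
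If $\chi\in C_c^\infty(\mu,\infty)$, then $\chi(D)q\in L^2(\R;\gk)$ by \eqref{b3} and Fatou's lemma. This function is uniformly continuous, so it tends to zero. Hence $\tp q_\infty\le\mu$.

If $\chi$ is supported outside $[0,\mu]$, then $\chi(H_0)F(p)=0$. Since $Q$ is compact,
\[
\|\chi(D)e(t)\|=\|Q^{1/2}e^{itH_0}\overline\chi(H_0)\delta\|\to0 .
\]
Together with \eqref{freq} and \eqref{volt} this gives \eqref{l2}, and then also $\tp h_\infty\le\mu$.

Finally, $V_j:=U_g(t_j,0)e^{it_jH_0}\to\Omega$ strongly by Lemma \ref{cook}, and
\[
\gr(t_j)V_j=V_j\bigl(F(p)+e^{-it_jH_0}Qe^{it_jH_0}\bigr).
\]
The right side tends strongly to $\Omega F(p)$. This proves \eqref{l3}.
\end{proof}

\subsection{Continuation to complex time}

The following proposition is the core of the paper. In it $\gk$ may be any Hilbert space.

\begin{prop}\label{entire}
Let $h:\R\to\gk$ be bounded and continuous, and put $g=a(\|h\|^2)$, $q=gh$. If $h$ and $q$ satisfy \eqref{l1} and \eqref{l2}, then $g$ has compact spectrum.
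\end{prop}

\begin{proof}
We may assume $h\not\equiv0$.

\medskip
\emph{Step 1: $g$ is meromorphic.} Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and $R>\mu$. Put
\[
h_R:=\chi(D/R)h,\qquad m_R(\omega):=1_{\omega<0}\bigl(1-\chi(\omega/R)\bigr)G(\omega).
\]
By \eqref{l1} and \eqref{l2},
\begin{equation}\label{fix}
h=h_R-m_R(D)q .
\end{equation}
The function $h_R$ is entire. In the strip $|\im z|<1/R$ it is bounded by $C_0\sup\|h\|$, with $C_0\ge1$ independent of $R$. The multiplier $m_1$ is a symbol of order $-1/2$, so its kernel is integrable. By scaling, $m_R(D)$ is convolution with a kernel of $L^1$ norm $CR^{-1/2}$.

For large $R$, the map
\[
u\mapsto h_R-m_R(D)\bigl[a(\langle u(\bar z),u(z)\rangle)\,u(z)\bigr]
\]
is therefore a contraction of the ball of radius $2C_0\sup\|h\|$. This is true both in the space of bounded holomorphic functions on the strip and in the space of bounded continuous functions on $\R$. By uniqueness of the fixed point, $h$ extends holomorphically to the strip. We fix such an $R$.

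In the strip, $n(z):=\langle h(\bar z),h(z)\rangle$ and $g=a(n)$ are holomorphic, and $q=gh$. By (F1), $h$ and $q$ are holomorphic in the whole half-plane $\im z>-1/R$. Choose $\xi$ with $\langle\xi,h\rangle\not\equiv0$. Then
\begin{equation}\label{quot}
g(z)=\frac{e^{i\mu z}\langle\xi,q(z)\rangle}{e^{i\mu z}\langle\xi,h(z)\rangle}
\end{equation}
continues $g$ to the upper half-plane as a quotient of bounded holomorphic functions. Since $g$ is real on $\R$, reflection makes it meromorphic in $\mathbb C$. By (F3), it remains to show that $g$ has no pole in the lower half-plane.

\medskip
\emph{Step 2: a Volterra equation along a ray.} Suppose $z_0$ is such a pole, of order $m\ge1$. For $|\beta|<\pi/2$ consider the segment
\[
z(\tau)=z_1-ie^{i\beta}\tau,\qquad0\le\tau\le\tau_0,
\]
which starts at a real point $z_1$ and ends at $z(\tau_0)=z_0$. Put
\[
\gamma(\tau):=\tfrac12e^{i\beta/2}g(z(\tau)),\qquad r:=\tau_0-\tau .
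\]
As $r\to0$ we have $\gamma^2\sim c\,e^{i(1-2m)\beta}r^{-2m}$, where $c\ne0$ does not depend on $\beta$. So we can choose $\beta$ such that the segment contains no other pole and, for small $r$,
\begin{equation}\label{reg}
|\re\gamma^2|\ge c_1r^{-2m},\qquad c_1>0 .
\end{equation}

Let $q_1:=\chi(D/R)q$, which is entire, and $q_2:=q-q_1$. The spectrum of $q_2$ lies in $(-\infty,-R]$, so $\|q_2(z)\|\le Ce^{-R\im z}$ for $\im z\ge0$. We have
\[
(m_R(D)q)(z)=\int_{e^{i\beta}\R_+}(4\pi\zeta)^{-1/2}q_2(z+i\zeta)\,d\zeta .
\]
Indeed, the integral multiplies $e^{-i\omega z}$ by $G(\omega)$ when $\omega<0$. The identity extends by bounded approximation to $\im z\ge0$, and by analyticity to $\im z>-1/R$.

Let $J$ be the half-integral,
\[
Ju(\tau):=\int_0^\tau\frac{u(s)}{\sqrt{\pi(\tau-s)}}\,ds,\qquad J^2u(\tau)=\int_0^\tau u(s)\,ds .
\]
By \eqref{fix}, for small $\tau\ge0$ the function $u(\tau)=h(z(\tau))$ solves
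\begin{equation}\label{ray}
u=\phi-J(\gamma u),
\end{equation}
where
\[
\phi(\tau):=h_R(z(\tau))+\frac{e^{i\beta/2}}2\Bigl(J[q_1(z(\cdot))](\tau)-\int_{-\infty}^0\frac{q_2(z(s))}{\sqrt{\pi(\tau-s)}}\,ds\Bigr).
\]
The function $\phi$ is holomorphic for $\re\tau>0$ and bounded near $\tau=0$.

We now let $u$ be the solution of the \emph{linear} equation \eqref{ray} on all of $[0,\tau_0)$. For every $\tau'<\tau_0$, the Neumann series converges uniformly in a thin sector $|\arg\tau|<\eps$, $|\tau|<\tau'$. Hence $u$ is real analytic on $(0,\tau_0)$. So is
\[
n_\beta(\tau):=\bigl\langle h(\overline{z(\tau)}),u(\tau)\bigr\rangle ,
\]
because $\overline{z(\tau)}$ lies in the upper half-plane. The identity $a(n_\beta(\tau))=g(z(\tau))$ holds for small $\tau$, and therefore on $(0,\tau_0)$. As $a$ is a non-constant polynomial, we conclude that
\begin{equation}\label{power}
|n_\beta(\tau)|\to\infty\quad\text{and}\quad|n_\beta(\tau)|\le Cr^{-m}\qquad\text{as }r\to0 .
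\end{equation}

\medskip
\emph{Step 3: a dichotomy.} Applying $J$ to \eqref{ray} and differentiating gives $(Ju)'=(J\phi)'-\gamma u$. Differentiating $J(\gamma u)-\gamma Ju$ under the integral sign gives
\[
(J(\gamma u))'(\tau)=\gamma(\tau)(Ju)'(\tau)+\frac1{2\sqrt\pi}\int_0^\tau\frac{\gamma(\tau)-\gamma(s)}{(\tau-s)^{3/2}}\,u(s)\,ds .
\]
We insert both identities into the derivative of \eqref{ray} and obtain
\begin{equation}\label{ode}
u'=\gamma^2u+\phi'-\gamma\,(J\phi)'-\frac1{2\sqrt\pi}\int_0^\tau\frac{\gamma(\tau)-\gamma(s)}{(\tau-s)^{3/2}}\,u(s)\,ds .
\end{equation}
Here $\phi'$ and $(J\phi)'$ are bounded near $\tau_0$, and
\[
|\gamma(\tau)-\gamma(s)|\le C\min\{r^{-m},\,r^{-m-1}(\tau-s)\}.
\]
For a unit vector $\xi\in\gk$ put $y=\langle\xi,u\rangle$ and $y^*(\tau)=\sup_{s\le\tau}|y(s)|$. Near $\tau_0$, equation \eqref{ode} gives
\[
|y'-\gamma^2y|\le Cr^{-m-1/2}(1+y^*),
\]
with $C$ independent of $\xi$. Since $m+\frac12<2m$, there is by \eqref{reg} a $\tau_1<\tau_0$ such that, for $\tau\in[\tau_1,\tau_0)$, the bound \eqref{reg} holds and
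\[
|y'-\gamma^2y|\le\tfrac14|\re\gamma^2|\,(1+y^*).
\]
Let $M:=1+\sup_{[0,\tau_1]}\|u\|$. At any time at which $|y|=y^*\ge M$, we have
\[
\Bigl|\frac{d}{d\tau}\log|y|-\re\gamma^2\Bigr|\le\tfrac12|\re\gamma^2| .
\]
If $\re\gamma^2<0$ on $[\tau_1,\tau_0)$, then $|y|$ can never reach $M$. If $\re\gamma^2>0$, then once $|y|$ has reached $M$ it keeps increasing, with logarithmic derivative at least $\frac12c_1r^{-2m}$. In both cases, exactly one of the following holds for each unit vector $\xi$:
\begin{itemize}
\item[(a)] $|y|<M$ on $[0,\tau_0)$;
\item[(b)] $|y|$ reaches $M$, increases from then on, and $|y|\ge e^{c_2/r}$ for some $c_2>0$ and all small $r$.
\end{itemize}

\medskip
\emph{Step 4: the contradiction.} Let $\gk_0$ be the space of those $\xi$ for which $\langle\xi,u\rangle$ is bounded. By the dichotomy, $|\langle\xi,u\rangle|\le M\|\xi\|$ on $\gk_0$. Thus $\gk_0$ is closed, and the projection of $u$ onto $\gk_0$ is bounded.

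The codimension of $\gk_0$ is at most one. Indeed, every two-dimensional subspace contains, for each $\tau$, a unit vector $\xi_\tau$ orthogonal to $u(\tau)$. By the dichotomy, $|\langle\xi_\tau,u\rangle|<M$ on $[0,\tau]$. Any limit point of $\xi_\tau$ as $\tau\to\tau_0$ is then a unit vector in $\gk_0$.

If $\gk_0=\gk$, then $n_\beta$ is bounded, contrary to \eqref{power}. Otherwise let $\xi_0$ be a unit vector orthogonal to $\gk_0$. Then
\[
n_\beta(\tau)=\bigl\langle h(\overline{z(\tau)}),\xi_0\bigr\rangle\,\langle\xi_0,u(\tau)\rangle+O(1).
\]
The first factor is analytic at $\tau_0$, and the second obeys (b). If the first factor vanishes identically, then $n_\beta$ is bounded. If not, it has at most a zero of finite order at $\tau_0$, and $n_\beta$ grows faster than any power of $1/r$. Both possibilities contradict \eqref{power}. Hence $g$ is entire.
\end{proof}

\subsection{The limiting coupling is constant}

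\begin{prop}\label{const}
The function $g_\infty$ is constant.
\end{prop}

\begin{proof}
Suppose it is not. By Propositions \ref{limit} and \ref{entire}, $g_\infty$ has compact spectrum. Since $g_\infty$ is real, $\sigma:=\tp g_\infty>0$.

Consider a solution $\psi(t)=U_\infty(t)\gr_\infty^{1/2}\xi$ whose trace $y=h_\infty\xi$ is not identically zero. Its source is $w=g_\infty y$. By \eqref{l1} and (F2),
\begin{equation}\label{tit}
\tp w=\tp y+\sigma .
\end{equation}

\emph{Empty leads.} Let $F=0$. Such a solution exists because $g_\infty=a(\|h_\infty\|^2)$ is not constant. By \eqref{l2}, $y$ and $w$ have the same spectrum outside $\{0\}$. Then \eqref{tit} forces $\tp w=0$ and $\tp y=-\sigma$, so $0$ is an isolated point of $\spec w$. Thus $w$ is the sum of a constant $c\ne0$ and a function with a bounded primitive.

Take $\eta\in C_c^\infty(\R)$ with $\eta(0)=1$, and put $\eta_L(x)=\eta(x/L)$. Averaging the identity
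\[
i\frac{d}{dt}\langle\eta_L,\psi\rangle=\langle H_0\eta_L,\psi\rangle+w
\]
over long times gives $|c|\le\|H_0\eta_L\|\,\|\psi\|=O(L^{-3/2})$. This is a contradiction.

\emph{Filled leads.} Let $F\ne0$, say $f_L\ne0$. Choose $\eps\in(0,\sigma)$ with $f_L(\eps)>0$. Take $\varphi\ne0$ whose Fourier transform belongs to $C_c^\infty(0,\sqrt\eps)$. By \eqref{l3},
\[
\Omega\varphi=\gr_\infty^{1/2}\,\Omega F(p)^{-1/2}\varphi ,
\]
so we may take $\psi(t)=U_\infty(t)\Omega\varphi$.

Apply \eqref{freq} to the solutions $U_{g_\infty}(t,-T)e^{iTH_0}\varphi$ and let $T\to\infty$, using \eqref{smooth}. We get
\[
\chi(D)(y-e_\varphi)=-(\chi G)(D)w,\qquad\chi\in C_c^\infty(\R\setminus\{0\}).
\]
Here $e_\varphi\not\equiv0$ has its spectrum in $(0,\eps)$. It follows that $y\not\equiv0$, and that $y$ and $w$ have the same spectrum outside $[0,\eps]$. Then \eqref{tit} forces $\tp w\in[0,\eps]$, and so
\[
\tp y\le\eps-\sigma<0 .
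\]

Choose $\chi\in C_c^\infty(\eps-\sigma,\infty)$ equal to $1$ near $[0,\eps]$. The function $\psi^+:=\chi(D)\psi$ has trace $\chi(D)y=0$, and its source $w^+:=\chi(D)w$ has spectrum in $[0,\eps]$. As $t\to-\infty$, both $\psi$ and $\psi^+$ are asymptotic to $e^{-itH_0}\varphi$. By \eqref{gr}, their norms are constant, and $d(t):=\|\psi(t)-\psi^+(t)\|^2$ satisfies
\[
\dot d=-2\re\bigl(i\,\overline{w^+}\,y\bigr).
\]
The spectrum of $\overline{w^+}y$ lies in $(-\infty,\eps-\sigma]$. Hence $\dot d$ has no spectrum in $I:=(\eps-\sigma,\sigma-\eps)$.

Let $\vartheta\ge0$ be a non-zero Schwartz function with spectrum in $I$. Then $\vartheta*d$ is constant. It tends to zero at $-\infty$, so it vanishes. Since $d\ge0$ is continuous, $d=0$. Thus $\psi=\psi^+$ and $y=0$, which is a contradiction.
\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let Assumption \ref{ass} hold, and let $\gr(t)$ be a global solution of \eqref{liou}, \eqref{init} with bounded density $n$. Every solution has these properties if the leading coefficient of $a$ is positive.
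\begin{itemize}
\item[\rm(i)] Every sequence $t_j\to\infty$ has a subsequence for which there is a self-consistent steady state $\gr_{g_\infty,\nu}$ such that $g(t_j+\cdot)\to g_\infty$ locally uniformly and
\[
\bigl\|1_I\bigl(\gr(t_j+t)-\gr_{g_\infty,\nu}\bigr)1_I\bigr\|_1\to0
\]
for every $t\in\R$ and every bounded interval $I$.
\item[\rm(ii)] If $a\ge0$ on $[0,\infty)$, then $g_\infty=\lim_{t\to\infty}g(t)$ exists, and $\gr(t)\to\gr_{g_\infty,0}$ in the same local trace norms.
\item[\rm(iii)] If, in addition, $a$ is non-decreasing on $[0,\infty)$, this limit is independent of $\kappa$ and $Q$.
\end{itemize}
\end{thm}

\begin{proof}
Global existence and boundedness are part of Proposition \ref{energy}.

(i) By Proposition \ref{const}, $g_\infty$ is constant, so $\Omega=W_{g_\infty}$. The orthogonal complement of the range of $\Omega$ is $\operatorname{Ran}P_{g_\infty}$, which has dimension at most one. Since $\gr_\infty\ge0$, formula \eqref{l3} gives $\gr_\infty=\gr_{g_\infty,\nu}$ for some $\nu\ge0$. The identity $g_\infty=a(\|h_\infty(0)\|^2)$ is then \eqref{sc}.

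We know that $\gr(t_j+t)\to\gr_\infty$ weakly. By \eqref{b1},
\[
1_I\gr(t_j+t)1_I=SB_jS^*,\qquad S:=1_I(1+H_0)^{-1/2},
\]
where the operators $B_j$ are uniformly bounded and converge weakly. Since $S$ is Hilbert-Schmidt, $SB_jS^*$ converges in trace norm.

(ii) The limit points of the continuous function $g(t)$ form a compact interval in $[0,\infty)$. By (i), all of them are zeros of $g\mapsto g-a(N(g))$. This function is real analytic and unbounded on $(0,\infty)$, so it cannot vanish on a non-trivial interval.

(iii) Since $N$ is non-increasing on $[0,\infty)$, the function $g\mapsto g-a(N(g))$ is now strictly increasing there. It has only one zero.
\end{proof}

\subsection{The case of empty leads}

Let $F=0$ and $Q=|\psi_0\rangle\langle\psi_0|$, with $\psi_0\in H^1(\R)$. Then $\psi(t)=U_g(t,0)\psi_0$ solves \eqref{nls}, and we may identify $h(t)$ with the number $\psi(t,0)$. For $\kappa=0$, the non-zero solitary waves are
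\[
c\,e^{ig^2t/4}e^{-|g||x|/2},\qquad g=a(|c|^2)<0 .
\]

\begin{thm}[Soliton resolution]\label{soliton}
Let $a$ and $\kappa$ satisfy Assumption \ref{ass}, and let $\psi$ be a global solution of \eqref{nls} with $\psi(t,0)$ bounded. There is a $\psi_+\in H^1(\R)$ such that
\begin{equation}\label{res}
\psi(t,x)=\psi(t,0)\,e^{-|g(t)||x|/2}+(e^{-itH_0}\psi_+)(x)+\epsilon(t,x),
\end{equation}
where $\|\partial_x\epsilon(t)\|_{L^2}+\|\epsilon(t)\|_{L^\infty}\to0$ as $t\to\infty$.

Unless $a(n)=a_1n$ with $a_1<0$, the limit $n_\infty=\lim_{t\to\infty}|\psi(t,0)|^2$ exists, and either $n_\infty=0$ or $a(n_\infty)<0$. In that case the first term in \eqref{res} tends to zero or converges, up to a phase, to one fixed solitary wave.
\end{thm}

\begin{proof}
By \eqref{b1}, $\psi(t)$ is bounded in $H^1$. By \eqref{gr}, $\langle e^{-itH_0}\varphi,\psi(t)\rangle$ converges for the vectors $\varphi$ used in Lemma \ref{cook}. Hence $e^{itH_0}\psi(t)$ converges weakly in $H^1$ to some $\psi_+$. Put
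\[
v(t):=\psi(t)-e^{-itH_0}\psi_+,\qquad\tilde v(t,p):=\int e^{-ipx}v(t,x)\,dx .
\]

Let $t_j\to\infty$. By Theorem \ref{main}, along a subsequence $g(t_j+\cdot)\to g_\infty$ and $\psi(t_j)$ converges weakly to $\psi_\infty=c\,e^{-|g_\infty||x|/2}$. Here $g_\infty=a(|c|^2)$, and $c=0$ unless $g_\infty<0$. Moreover, $q(t_j+t)\to g_\infty c\,e^{ig_\infty^2t/4}$ locally uniformly. We claim that
\begin{equation}\label{strong}
\|\partial_x(v(t_j)-\psi_\infty)\|_{L^2}\to0 .
\end{equation}

Fix $\eps>0$ and a smooth function $\chi$ which vanishes on $(-\infty,\eps]$ and equals $1$ on $[2\eps,\infty)$. By \eqref{b3}, $q^+:=\chi(D)q$ belongs to $H^{1/4}(\R)$. For $p^2\ge4\eps$ put
\[
\ell_p(\omega):=\frac{1-\chi(\omega)}{p^2-\omega}.
\]
Splitting $\ell_p$ into dyadic pieces shows that its convolution kernel has $L^1$ norm at most $C_\eps\,p^{-2}\log(2+p^2)$. The kernel of $\partial_p\ell_p$ is bounded in $L^1$, locally uniformly in $p$. For $t>0$ and $p^2>4\eps$,
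\begin{equation}\label{split}
\tilde v(t,p)=-(\ell_p(D)q)(t)+i\int_t^\infty e^{ip^2(s-t)}q^+(s)\,ds .
\end{equation}
Indeed, both sides solve $(p^2-D)u=-q$. After multiplication by $e^{ip^2t}$, each of the three terms tends to zero as $t\to\infty$, as a distribution in $p$. For the first term on the right this follows by integration by parts in $p$.

The norm of the last term in $L^2(p^2dp)$ is at most $C\|1_{(t,\infty)}q^+\|_{H^{1/4}}$. This tends to zero, because multiplication by the characteristic function of a half-line is bounded on $H^{1/4}$ and $C_c^\infty$ is dense. By dominated convergence, the first term on the right of \eqref{split}, taken at $t=t_j$, converges in $L^2(\{p^2>4\eps\},p^2dp)$ to
\[
-\frac{g_\infty c}{p^2+g_\infty^2/4}.
\]
This is the Fourier transform of $\psi_\infty$. The momenta $p^2\le4\eps$ contribute $O(\eps)$ to the square of the norm in \eqref{strong}, since $v$ is bounded in $L^2$. As $\eps$ is arbitrary, \eqref{strong} follows.

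The convergence also holds in $L^\infty$, because $\|u\|_\infty^2\le\|u\|_{L^2}\|u'\|_{L^2}$. The first term in \eqref{res} converges to $\psi_\infty$ in the same two norms along $t_j$. Since the original sequence was arbitrary, \eqref{res} is proved.

It remains to discuss $n(t)$. Apply \eqref{en} to $\psi$, and also to the time reversed solution $\overline{\psi(t-\cdot)}$. This shows that \eqref{en} is an equality in the present case. Hence $\|\partial_x\psi(t)\|^2+A(n(t))$ has a limit $E$. By \eqref{strong},
\[
\|\partial_x\psi(t_j)\|^2\to\|\partial_x\psi_+\|^2+\|\partial_x\psi_\infty\|^2,\qquad\|\partial_x\psi_\infty\|^2=-\tfrac12|c|^2a(|c|^2).
\]
So every limit point $n$ of $n(t)$ solves
\[
A(n)-\tfrac12\,n\,a(n)=E-\|\partial_x\psi_+\|^2 .
\]
The left side is a non-constant polynomial unless $a(n)=a_1n$. As the limit points form an interval, there is only one of them. If $a(n)=a_1n$ with $a_1>0$, then $g_\infty\ge0$, so $c=0$ and $n(t)\to0$.
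\end{proof}

\section{The stationary current and the Landauer-B\"uttiker formula}\label{s4}

Let $\theta\in C_c^\infty(\R\setminus\{0\})$ be real with $\int\theta\,dx=1$, and let $\Theta$ be a primitive of $\theta$. The current operator is $i[H_g,\Theta]=\theta p+p\theta$. For a state obeying \eqref{b1}, its expectation is
\[
\mathfrak I(\gr):=2\re\Tr\bigl(\gr^{1/2}\,\theta p\,\gr^{1/2}\bigr).
\]

\begin{thm}\label{current}
Under the hypotheses of Theorem \ref{main},
\[
\lim_{t\to\infty}\Bigl\{\mathfrak I(\gr(t))-\frac1{2\pi}\int_0^\infty\bigl(f_L(E)-f_R(E)\bigr)\frac{4E}{4E+g(t)^2}\,dE\Bigr\}=0 .
\]
In the situation of Theorem \ref{main}\,{\rm(iii)}, the current therefore has a limit which is independent of the switching.
\end{thm}

\begin{proof}
Choose a real $\theta_1\in C_c^\infty$ with $\theta_1\theta=\theta$. By \eqref{b1}, the operators $\theta_1\gr^{1/2}$ and $\theta p\gr^{1/2}$ are Hilbert-Schmidt. For the second one, split the momenta at $p^2=\mu+1$. Their norms are bounded in terms of the constants in \eqref{b1}, and
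\[
\|\theta_1(1-\Pi_\Lambda)\gr^{1/2}\|_{\rm HS}\le C\Lambda^{-1/2}.
\]
Hence $\mathfrak I(\gr)$ is well defined, and
\[
\mathfrak I(\gr)=2\re\Tr(\gr\,\Pi_\Lambda\theta p)+O(\Lambda^{-1/2}).
\]
The operator $\Pi_\Lambda\theta p$ is trace class. Thus $\mathfrak I$ is continuous under weak convergence of states which obey \eqref{b1} uniformly.

By Theorem \ref{main}, it only remains to compute $\mathfrak I(\gr_{g,\nu})$. The bound state is real and carries no current. The generalized eigenfunction with incoming momentum $p$ is
\[
(2\pi)^{-1/2}\Bigl(e^{ipx}+\frac{g}{2i|p|-g}\,e^{i|p||x|}\Bigr).
\]
It carries the current $\frac{p}{\pi}\cdot\frac{4p^2}{4p^2+g^2}$ at every $x\ne0$. Integrating against $F(p)\,dp$ and substituting $E=p^2$ gives the stated formula.
\end{proof}

\end{document}
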